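\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{caution}[thm]{Caution}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pvd}{pvd}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\fmod}{mod}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Recovering a triangulated category from a heart]{Recovering a triangulated category from the heart of a cluster tilting object}
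\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cluster tilting object $T$ in a Hom-finite triangulated category gives a torsion pair whose heart is the module category of $\Lambda=\End(T)$.
For algebraic triangulated categories over a perfect field, we determine which algebras occur, and what must be added to $\Lambda$ to recover the category.
Enhanced categories with a cluster tilting object correspond bijectively to triples $(\Lambda,\Omega,\eta)$, where $\Lambda$ is Gorenstein of dimension at most one, $\Omega$ is a dualizing bimodule, and $\eta\colon\Omega\to\Lambda[4]$ is a morphism of bimodule complexes with perfect cone.
A shift of this cone has an essentially unique dg algebra structure, and the category is its singularity category.
If $\Lambda$ is hereditary, this gives the recognition theorem of Keller and Reiten.
If $\Lambda$ is self-injective, it gives the correspondence of Jasso and Muro.
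In general $\eta$ cannot be omitted: we exhibit uncountably many inequivalent dg cluster categories with the same Jacobian algebra.
The classification also holds for $d$-cluster tilting objects without small negative self-extensions.
\end{abstract}

\maketitle

\section{Introduction}
We work over a perfect field $k$, and put $D=\Hom_k(-,k)$.
Modules are right modules unless stated otherwise. Bimodules over an algebra $\Lambda$ are regarded as modules over $\Lambda^e=\Lambda^{\op}\otimes_k\Lambda$.
For full subcategories $\mathcal{M},\mathcal{N}$ of a triangulated category, $\mathcal{M}*\mathcal{N}$ consists of the objects $X$ which admit a distinguished triangle $M\to X\to N\to M[1]$ with $M\in\mathcal{M}$ and $N\in\mathcal{N}$.

Let $\cC$ be a Hom-finite, idempotent complete triangulated category.
Every torsion pair in $\cC$ has an abelian heart \cite{N}, which receives a cohomological functor from $\cC$ \cite{AN}.
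A basic case is the torsion pair $(\add T[-1],\add T)$ given by a cluster tilting object $T$.
Its heart is
\[ \cC/\add T\simeq\fmod\Lambda,\qquad \Lambda=\End_{\cC}(T). \]
This passage from $\cC$ to $\Lambda$ raises two questions. Which algebras $\Lambda$ occur, and how can $\cC$ be recovered from $\Lambda$?

It is known that $\Lambda$ is Gorenstein of dimension at most one \cite{KR1}, \cite{KZ}. If $\cC$ is $2$-Calabi--Yau, the singularity category of $\Lambda$ is $3$-Calabi--Yau \cite{KR1}.
For algebraic $\cC$, recovery from $\Lambda$ is understood at the two ends of this class of algebras.
\begin{itemize}
\item If $\Lambda$ is hereditary and $\cC$ is $2$-Calabi--Yau, then $\cC$ is the cluster category of $\Lambda$. This is due to Keller and Reiten \cite{KR2}, over an algebraically closed field; see also \cite{H}.
\item If $\add T[2]=\add T$, then $\Lambda$ is self-injective. Jasso and Muro \cite{JM} showed that $\cC$ is then determined by $\Lambda$ and an invertible bimodule, and that the algebras which occur are the twisted $4$-periodic ones.
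\end{itemize}
Many cluster-tilted algebras are neither hereditary nor self-injective.
For general $\Lambda$, the earlier structure theorems known to us describe $\cC$ by a dg algebra or a potential which is extracted from an enhancement of $\cC$, as in \cite{T}, \cite{KaY}, \cite{KL}.

We answer both questions for all algebraic $\cC$, in terms of the homological algebra of $\Lambda$.
Call a bimodule $\Omega$ {\it dualizing} if $D\Omega$ is invertible. For basic $\Lambda$, this means that $\Omega$ is $D\Lambda$ twisted by an automorphism.
\begin{enumerate}
\item An algebra $\Lambda$ occurs if and only if it is Gorenstein of dimension at most one, and $\Lambda[4]$ is isomorphic to a dualizing bimodule $\Omega$ in the singularity category of $\Lambda^e$ (Corollary \ref{CorWhich}).
\item The pairs $(\cC,T)$, taken with a dg enhancement, are classified by $\Lambda$, $\Omega$ and such an isomorphism $\eta\in\Ext^4_{\Lambda^e}(\Omega,\Lambda)$. Moreover $\cC$ is the singularity category of a dg algebra $E$ with cohomology $\Lambda\oplus\Omega[-3]$, which is determined by $\eta$ (Theorem \ref{ThmMain}).
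\item In the two cases above, $\eta$ carries no information (Corollary \ref{CorEnds}). In general it does, even for $2$-Calabi--Yau categories over $\mathbb{C}$ (Example \ref{ExFamily}).
\end{enumerate}
We prove (1) and (2) for $d$-cluster tilting objects, for every $d\geq2$, under the condition that $\cC(T,T[i])=0$ for $1-d<i<0$. This condition is empty for $d=2$, and it holds in the settings of \cite{KR2} and \cite{JM}.

In \cite{JM}, obstruction theory is applied to the derived endomorphism algebra of $T$. We apply it instead to the Koszul dual algebra $E$, for which the obstruction groups themselves vanish (Lemma \ref{LemVanish}).
For $\eta=0$ and $\Omega=D\Lambda$, the algebra $E$ is the trivial extension used by Keller \cite{K2} and Amiot \cite{A}.
The method of building a multiplication on a cone comes from topology \cite{R}, \cite{An}, \cite{Bu}.

\begin{caution}
We classify dg enhancements together with a chosen object. Enhancements of a triangulated category need not be unique in general (see \cite{RSV}), and we make no claim about their uniqueness here.
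Also, $\Omega\cong D\Lambda$ is necessary for $\cC$ to be $d$-Calabi--Yau, but we do not determine which triples give Calabi--Yau categories.
\end{caution}

\section{Preliminaries}

Fix an integer $d\geq2$.
For a dg algebra $R$, let $\cD(R)$ be its derived category, and write $\Hom_R$ for morphisms in $\cD(R)$.
Let $\per R$ be the thick subcategory generated by $R$. Let $\pvd R$ consist of the objects with finite-dimensional total cohomology.
We write $X\in\cD^{\leq n}$ if $H^iX=0$ for $i>n$, and define $\cD^{\geq n}$ similarly.
Tensor products are derived, except in the proof of Proposition \ref{PropModel}.

\begin{dfn}
A dg algebra $A$ is {\it $d$-cluster tilting} if it satisfies the following.
\begin{itemize}
\item[(C1)] Each $H^iA$ is finite-dimensional.
\item[(C2)] $H^iA=0$ for $0<i<d$, and $\per A=\add A*\add A[1]*\cdots*\add A[d-1]$.
\item[(C3)] $H^iA=0$ for $1-d<i<0$.
\end{itemize}
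\end{dfn}

\begin{rem}
Conditions (C1) and (C2) say that $\per A$ is Hom-finite and that $A$ is a $d$-cluster tilting object in it (cf.~\cite{IYo}).
Conversely, let $T$ be a $d$-cluster tilting object in a Hom-finite, idempotent complete, algebraic triangulated category $\cC$. Then $(\cC,T)\simeq(\per A,A)$, where $A$ is the derived endomorphism algebra of $T$ in an enhancement \cite{K1}.
Thus classifying enhanced pairs $(\cC,T)$ means classifying the algebras $A$ up to quasi-isomorphism.
All three conditions pass to $A^{\op}$, by the duality $\RHom_A(-,A)$.
\end{rem}

\begin{dfn}
A {\it $d$-triple} $(\Lambda,\Omega,\eta)$ consists of
\begin{enumerate}
\item a finite-dimensional algebra $\Lambda$ of self-injective dimension at most one on both sides,
\item a dualizing $\Lambda$-bimodule $\Omega$,
\item a class $\eta\in\Ext^{d+2}_{\Lambda^e}(\Omega,\Lambda)$ whose cone belongs to $\per\Lambda^e$.
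\end{enumerate}
An {\it isomorphism} of $d$-triples is an isomorphism of algebras, together with a compatible isomorphism of bimodules, which matches the two classes.
\end{dfn}

\begin{rem}\label{RemDual}
By Morita theory, $\Omega$ is dualizing if and only if $\Hom_\Lambda(-,\Omega)$ is a duality between $\fmod\Lambda$ and $\fmod\Lambda^{\op}$.
In this case $\Omega$ is an injective cogenerator on each side, and $\End_\Lambda(\Omega)=\Lambda$.
Condition (1) then says that $\Omega$ has projective dimension at most one on each side. It implies that $-\otimes_\Lambda\Omega$ is an autoequivalence of $\cD(\Lambda)$, with inverse $\RHom_\Lambda(\Omega,-)$.
\end{rem}

We use some standard facts.
Let $\Gamma$ be a dg algebra with $H^i\Gamma=0$ for $i>0$, and with each $H^i\Gamma$ finite-dimensional. We always replace it by $\tau_{\leq0}\Gamma$, so that it maps onto $\Lambda=H^0\Gamma$. Put
\[ X^\vee=\RHom_\Gamma(X,\Gamma),\qquad \cF_m=\add\Gamma*\add\Gamma[1]*\cdots*\add\Gamma[m], \]
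and use the same notation for left modules.
\begin{itemize}
\item[(F1)] $(\cD^{\leq0},\cD^{\geq0})$ is a $t$-structure on $\cD(\Gamma)$ whose heart is the category of $\Lambda$-modules.
\item[(F2)] An object $X\in\per\Gamma$ belongs to $\cF_m$ if and only if $X\in\cD^{\leq0}$ and $X^\vee\in\cD^{\leq m}$ (see \cite{AI}).
\item[(F3)] If $Y\in\cD(\Gamma)$ is bounded above and $Y\otimes_\Gamma\Lambda=0$, then $Y=0$. Indeed, $Y$ and $Y\otimes_\Gamma\Lambda$ have the same top cohomology.
\item[(F4)] An object $K\in\pvd\Lambda^e$ is represented by a bounded complex of finitely generated projective bimodules in degrees $\geq-m$ if and only if $S\otimes_\Lambda K\otimes_\Lambda S'\in\cD^{\geq-m}$ for all simple right modules $S$ and simple left modules $S'$.
\end{itemize}
Fact (F4) follows from a minimal projective resolution of $K$. It uses that $k$ is perfect, so that $S'\otimes_kS$ is a semisimple bimodule.

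\section{Truncation of the endomorphism algebra}

The results of this section are essentially known; compare \cite{A}, \cite{G}, \cite{IYa} for Lemma \ref{LemDomain}, and \cite{T}, \cite{KaY} for Proposition \ref{PropTrunc}. We give proofs, since we need them without any Calabi--Yau assumption.

\begin{dfn}
A dg algebra $\Gamma$ is {\it $d$-regular} if it satisfies the following.
\begin{itemize}
\item[(R1)] Each $H^i\Gamma$ is finite-dimensional, and $H^i\Gamma=0$ unless $i=0$ or $i\leq1-d$.
\item[(R2)] Every finite-dimensional right or left $H^0\Gamma$-module $M$ is perfect over $\Gamma$, and $M^\vee$ has cohomology only in degree $d+1$.
\end{itemize}
\end{dfn}

Let $\Gamma$ be $d$-regular and $\Lambda=H^0\Gamma$. Then $\pvd\Gamma\subseteq\per\Gamma$, and every module $M$ as in (R2) belongs to $\cF_{d+1}$, by (F2).
The functors $M\mapsto M^\vee[d+1]$ are mutually inverse exact dualities between $\fmod\Lambda$ and $\fmod\Lambda^{\op}$. Hence
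\[ \Omega_\Gamma=H^{d+1}\RHom_{\Gamma^{\op}}(\Lambda,\Gamma) \]
is a dualizing bimodule.

\begin{lem}\label{LemDomain}
Let $\Gamma$ be $d$-regular, and put $\cC_\Gamma=\per\Gamma/\pvd\Gamma$.
\begin{enumerate}
\item $\Hom_\Gamma(\Gamma,\Gamma[i])\to\cC_\Gamma(\Gamma,\Gamma[i])$ is bijective for $i\leq d-1$.
\item The quotient functor restricts to an equivalence $\cF_{d-1}\to\cC_\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
For $X\in\per\Gamma$, the morphisms $\tau_{\leq-n}X\to X$ have cones in $\pvd\Gamma$. They are cofinal among morphisms with this property, because $\Hom_\Gamma(\tau_{\leq-n}X,N)=0$ for $N\in\pvd\Gamma$ and $n\gg0$. Thus
\[ \cC_\Gamma(X,Y)=\varinjlim_n\Hom_\Gamma(\tau_{\leq-n}X,Y). \]
By (R2), we have $\Hom_\Gamma(N,\Gamma[i])=0$ for $N\in\pvd\Gamma\cap\cD^{\leq0}$ and $i\leq d$.
Let $X\in\per\Gamma\cap\cD^{\leq0}$, and let $Y$ be either an object of $\cF_{d-1}$ or $\Gamma[i]$ with $i\leq d-1$.
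Then $\tau_{>-n}X$ has no nonzero morphism to $Y$ or to $Y[1]$. Hence $\Hom_\Gamma(X,Y)\cong\cC_\Gamma(X,Y)$.
This proves (1), and the full faithfulness in (2).

Let $X\in\per\Gamma$ be arbitrary. Put $X_1=\tau_{\leq0}X$ and $X_2=(\tau_{\leq d-1}(X_1^\vee))^\vee$. We have a distinguished triangle
\[ N\to X_1\to X_2\to N[1],\qquad N=(\tau_{\geq d}(X_1^\vee))^\vee. \]
By (R2), $N\in\pvd\Gamma\cap\cD^{\leq1}$. So $X_2\in\cD^{\leq0}$, and $X_2\in\cF_{d-1}$ by (F2). Since $X\cong X_2$ in $\cC_\Gamma$, we obtain (2).
\end{proof}

\begin{prop}\label{PropTrunc}
The assignment $A\mapsto\Gamma=\tau_{\leq0}A$ is a bijection from quasi-isomorphism classes of $d$-cluster tilting dg algebras to those of $d$-regular dg algebras.
Moreover $\per A\simeq\cC_\Gamma$, and $H^dA\cong\Omega_\Gamma$ as bimodules.
\end{prop}
\begin{proof}
Let $\Gamma$ be $d$-regular, and let $A_\Gamma$ be the endomorphism algebra of $\Gamma$ in the dg quotient \cite{Dr} enhancing $\cC_\Gamma$.
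By Lemma \ref{LemDomain} (2) and (F2), the category $\cC_\Gamma$ is Hom-finite and idempotent complete, so it is $\per A_\Gamma$.
Lemma \ref{LemDomain} also shows that $A_\Gamma$ is $d$-cluster tilting and that $\tau_{\leq0}A_\Gamma\simeq\Gamma$.

Conversely, let $A$ be $d$-cluster tilting, and put $\Gamma=\tau_{\leq0}A$ and $Q=-\otimes_\Gamma A$. Condition (R1) is clear.
Since $A/\Gamma\in\cD^{\geq d}$, the cone of $Y\to QY$ lies in $\cD^{\geq1}$ for every $Y\in\cF_{d-1}$. Therefore $Y\cong\tau_{\leq0}QY$, and
\begin{equation}\label{EqLift}
\Hom_\Gamma(X,Y)\cong\Hom_A(QX,QY)\qquad(X\in\cD^{\leq0},\ Y\in\cF_{d-1}).
\end{equation}
An object of $\add A*\cdots*\add A[m]$ is the cone of a morphism from an object of $\add A*\cdots*\add A[m-1]$ to an object of $\add A$.
By \eqref{EqLift} and induction on $m\leq d-1$, it is the image of an object of $\cF_m$. Thus $Q\colon\cF_{d-1}\to\per A$ is an equivalence.

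Let $M\in\fmod H^0\Gamma$. A projective presentation of $M$ gives $Z\in\cF_1$ with $H^0Z=M$. Choose $Y\in\cF_{d-1}$ with $QY[1]\cong QZ$.
By \eqref{EqLift}, this isomorphism comes from a morphism $Y[1]\to Z$, which is bijective on $H^i$ for $i<0$. So its cone is $M$.
It follows that $M\in\cF_{d+1}$ and $QM=0$.
The first property gives $M^\vee\in\cD^{\leq d+1}$. The second gives $\RHom_\Gamma(M,A)=0$, and hence
\[ M^\vee\cong\RHom_\Gamma(M,A/\Gamma)[-1]\in\cD^{\geq d+1},\qquad H^{d+1}M^\vee\cong\Hom_{H^0\Gamma}(M,H^dA). \]
The same argument applies to left modules. Thus $\Gamma$ is $d$-regular, and $\Omega_\Gamma\cong H^dA$.

Finally, $Q$ kills $\pvd\Gamma$, so it induces a functor $\cC_\Gamma\to\per A$ which lifts to the dg quotient. It is an equivalence, because both categories are equivalent to $\cF_{d-1}$. Hence $A_\Gamma\simeq A$.
\end{proof}

\section{The triple associated with a cluster tilting object}

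Let $\Gamma$ be $d$-regular, and put $\Lambda=H^0\Gamma$.
We write $B_\Gamma$ for $\Lambda$ regarded as a $\Gamma$-$\Lambda$-bimodule, and put
\[ E_\Gamma=\REnd_{\Gamma^{\op}}(B_\Gamma)^{\op}. \]
We compute $E_\Gamma$ from a homotopically injective bimodule resolution of $B_\Gamma$. Then the right action of $\Lambda$ is a homomorphism of dg algebras $\Lambda\to E_\Gamma$, and $B_\Gamma$ becomes a $\Gamma$-$E_\Gamma$-bimodule.

\begin{prop}\label{PropTriple}
There is a distinguished triangle
\[ \Lambda\longrightarrow E_\Gamma\longrightarrow\Omega_\Gamma[-d-1]\overset{\eta_\Gamma}{\longrightarrow}\Lambda[1] \]
in $\cD(\Lambda^e)$, and $(\Lambda,\Omega_\Gamma,\eta_\Gamma)$ is a $d$-triple.
\end{prop}
\begin{proof}
We drop the subscript $\Gamma$. Put $I=\tau_{<0}\Gamma$, which lies in $\cD^{\leq1-d}$. We have a distinguished triangle
\[ \RHom_{\Gamma^{\op}}(B,I)\to\Omega[-d-1]\to E\to\RHom_{\Gamma^{\op}}(B,I)[1]. \]
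Since $B\in\cF_{d+1}$, its first term lies in $\cD^{\leq2}$.
Hence $H^iE=0$ for $i\geq2$ with $i\neq d+1$, and $H^{d+1}E\cong\Omega$ as bimodules.
For $i\leq1$, (F1) gives $H^iE=\Ext^i_{\Lambda^{\op}}(\Lambda,\Lambda)$. This yields the required triangle.

Put $K=\Lambda\otimes_\Gamma\Lambda$. Then $E\cong\RHom_{\Lambda^{\op}}(K,\Lambda)$ in $\cD(\Lambda^e)$.
For simple modules $S$ and $S'$, the complex $S\otimes_\Lambda K\otimes_\Lambda S'=S\otimes_\Gamma S'$ lies in $\cD^{\geq-d-1}$. So $K\in\per\Lambda^e$, by (F4).

As a complex of left modules, $K$ is the direct sum of $\Lambda$ and $(\Lambda\otimes_\Gamma I)[1]$, and the second summand lies in $\cD^{\leq-d}$.
Dualizing, we see that the right module $\Omega$ is perfect, and that
\[ \RHom_\Lambda(\Omega,\Lambda)[d+1]\cong(\Lambda\otimes_\Gamma I)[1]\in\cD^{\leq-d}. \]
Thus $\Ext^j_\Lambda(\Omega,\Lambda)=0$ for $j\geq2$, and $\Omega$ has projective dimension at most one.
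Since $\Omega$ is an injective cogenerator, the same holds for the right module $D\Lambda$. Applying this to $\Gamma^{\op}$, we obtain it for the left module $D\Lambda$ as well.

Finally, $E$ lies in the thick subcategory of $\cD(\Lambda^e)$ generated by
\[ \RHom_{\Lambda^{\op}}(\Lambda\otimes_k\Lambda,\Lambda)\cong D\Lambda\otimes_k\Lambda. \]
This bimodule is perfect by the previous paragraph. Hence so is $E$, which is a shift of the cone of $\eta$.
\end{proof}

\section{Multiplication on the cone}

In this section we fix a $d$-triple $(\Lambda,\Omega,\eta)$. Put $L=\Omega[-d-1]$ and $\Theta=L[1]$, and take a distinguished triangle
\begin{equation}\label{EqCone}
\Lambda\overset{u}{\longrightarrow}V\overset{p}{\longrightarrow}L\overset{\eta}{\longrightarrow}\Lambda[1]
\end{equation}
in $\cD(\Lambda^e)$. By assumption, $V$ is perfect.
Let $\Theta^n$ be the $n$-th tensor power of $\Theta$ over $\Lambda$.
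As a complex of right modules, $\Theta$ is represented by finitely generated projectives in degrees $d-1$ and $d$. So $\Theta^n$ is represented by a bounded complex of finitely generated projectives in degrees $\geq n(d-1)$. Consequently
\begin{equation}\label{EqEstimate}
\RHom_\Lambda(\Theta^n,X)\in\cD^{\leq m-n(d-1)}\qquad\text{for all }X\in\cD^{\leq m}.
\end{equation}

\begin{lem}\label{LemVanish}
$\Hom_{\Lambda^e}(\Theta^n,V[j])=0$ for all $n\geq2$ and $j\geq2$.
\end{lem}
\begin{proof}
Put $K=\RHom_\Lambda(V,\Lambda)$. It lies in the thick subcategory generated by the perfect bimodule $\Lambda\otimes_kD\Lambda$. So $K\in\per\Lambda^e$, and $V\cong\RHom_{\Lambda^{\op}}(K,\Lambda)$.

We first show that $K$ is represented by projective bimodules in degrees $\geq-d-1$.
Let $S$ be a simple right module. Then $S\otimes_\Lambda K\cong\RHom_\Lambda(V,S)$ is perfect over $\Lambda$, and \eqref{EqCone} gives a distinguished triangle
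\[ \RHom_\Lambda(L,S)\to S\otimes_\Lambda K\to S\to\RHom_\Lambda(L,S)[1]. \]
We have $\Hom_\Lambda(S,\Lambda[i])=0$ for $i>1$. By Remark \ref{RemDual}, we also have
\[ \Hom_\Lambda(\RHom_\Lambda(L,S),\Lambda[i])\cong\Hom_\Lambda(S,L[i])=0\qquad(i>d+1), \]
since $\Omega$ is injective.
Hence $\Hom_\Lambda(S\otimes_\Lambda K,\Lambda[i])=0$ for $i>d+1$.
By (F2), the perfect complex $S\otimes_\Lambda K$ is represented by projectives in degrees $\geq-d-1$. The assertion now follows from (F4).

By adjunction,
\[ \RHom_{\Lambda^e}(\Theta^n,V)\cong\RHom_{\Lambda^e}(K\otimes_\Lambda\Theta^n,\Lambda). \]
If we replace $K$ by $\Lambda\otimes_k\Lambda$, the right hand side becomes $\RHom_\Lambda(\Theta^n,\Lambda)$.
So the left hand side is a finite extension of direct summands of sums of the complexes $\RHom_\Lambda(\Theta^n,\Lambda)[-i]$ with $i\leq d+1$.
By \eqref{EqEstimate}, it has no cohomology in degrees above $d+1-n(d-1)$. For $n\geq2$, this number is at most $3-d\leq1$.
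\end{proof}

\begin{dfn}
A {\it model} of $(\Lambda,\Omega,\eta)$ is a dg algebra $E$ with a homomorphism $\Lambda\to E$, such that there is an isomorphism $V\cong E$ in $\cD(\Lambda^e)$ compatible with the morphisms from $\Lambda$.
\end{dfn}

For instance, $E_\Gamma$ is a model of $(\Lambda,\Omega_\Gamma,\eta_\Gamma)$.

\begin{prop}\label{PropModel}
Every $d$-triple has a model. Any two models $E,E'$ are $A_\infty$-quasi-isomorphic under $\Lambda$.
In particular, their derived dg categories are quasi-equivalent, compatibly with restriction to $\Lambda$.
\end{prop}
\begin{proof}
Represent $L$ by a bounded above complex $P$ of projective bimodules, and $\eta$ by a chain map. We take $V=\Lambda\oplus P$ with the cone differential, so that $\Lambda$ is a subcomplex and $V/\Lambda=P$.
In this proof, tensor powers are ordinary tensor powers over $\Lambda$. The complex $P^{\otimes n}$ is a bounded above complex of projective bimodules, and it represents $\Theta^n[-n]$.
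Call a bimodule map on $V^{\otimes n}$ {\it normalized} if it vanishes whenever one argument is $1$. Such maps are the same as bimodule maps on $P^{\otimes n}$.
We write $\partial$ for the differential of a complex of maps.

{\it Existence.}
We construct bimodule maps $m_n\colon V^{\otimes n}\to V$ of degree $2-n$ which form a strictly unital $A_\infty$-structure. Here $m_1$ is the differential.

Let $m_2'$ be given by the two actions of $\Lambda$ on $\Lambda\otimes V+V\otimes\Lambda$, and by zero on $P\otimes P$.
Then $\partial m_2'$ is a normalized cycle of degree $1$. Its class lies in $\Hom_{\Lambda^e}(\Theta^2,V[3])$, which is zero by Lemma \ref{LemVanish}.
So we can correct $m_2'$ by a normalized map to obtain a chain map $m_2$ with unit $1$.

Let $n\geq3$, and suppose that $m_2,\ldots,m_{n-1}$ satisfy the Stasheff identities of arity less than $n$, with $m_i$ normalized for $i\geq3$.
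The identity of arity $n$ has the form $\partial m_n=r_n$, where $r_n$ is a signed sum of composites of two of the maps $m_2,\ldots,m_{n-1}$.
The earlier identities formally imply that $r_n$ is a cycle \cite[Appendix B]{LH}.
It is normalized: if an argument is $1$, then every term vanishes except for two terms in which $m_2$ is applied to that argument, and these two cancel.
As $r_n$ has degree $3-n$, its class lies in $\Hom_{\Lambda^e}(\Theta^n,V[3])=0$. Hence a normalized solution $m_n$ exists.

Composing with the projections from tensor powers over $k$, we obtain a strictly unital $A_\infty$-algebra $V$ over $k$, with a strict morphism $\Lambda\to V$.
Let $E$ be the dg endomorphism algebra of the right $A_\infty$-module $V$. Left multiplication defines a homomorphism $\Lambda\to E$.
The first component of the Yoneda morphism $V\to E$ is a quasi-isomorphism of complexes of bimodules which extends it. So $E$ is a model.

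{\it Uniqueness.}
Let $E'$ be any model. Since $P$ is a bounded above complex of projective bimodules, the isomorphism $V\cong E'$ is represented by a chain map $f_1$ which extends $\Lambda\to E'$.
We extend $f_1$ to an $A_\infty$-morphism whose components $f_n\colon V^{\otimes n}\to E'$ are normalized bimodule maps for $n\geq2$.
Given $f_1,\ldots,f_{n-1}$, the equation of arity $n$ has the form $\partial f_n=r_n'$. As before, $r_n'$ is a normalized cycle, now of degree $2-n$.
Its class lies in
\[ \Hom_{\Lambda^e}(\Theta^n,E'[2])\cong\Hom_{\Lambda^e}(\Theta^n,V[2])=0, \]
again by Lemma \ref{LemVanish}. So $f_n$ exists.

Thus every model receives an $A_\infty$-quasi-isomorphism from $V$, whose restriction to $\Lambda$ is the given homomorphism.
Restriction along an $A_\infty$-quasi-isomorphism is a quasi-equivalence of derived dg categories \cite{LH}, and the last assertion follows.
\end{proof}

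\section{Construction of the inverse correspondence}

We keep the notation of the previous section, and fix a model $E$.
The restriction functor $U\colon\cD(E)\to\cD(\Lambda)$ preserves coproducts and reflects isomorphisms. Its left and right adjoints are
\[ F=-\otimes_\Lambda E,\qquad G=\RHom_\Lambda(E,-). \]
By \eqref{EqCone}, the cone of the unit $X\to UFX$ is $X\otimes_\Lambda L$.

\begin{lem}\label{LemHom}
Let $N,N'\in\cD(E)$ satisfy $UN\in\add\Lambda$ and $UN'\in\pvd\Lambda\cap\cD^{\leq0}$.
Then $\Hom_E(N,N'[i])$ is finite-dimensional for every $i$, and the map
\[ U\colon\Hom_E(N,N'[i])\to\Hom_\Lambda(UN,UN'[i]) \]
is bijective for $i>1-d$.
\end{lem}
\begin{proof}
Put $N_0=N$, and let $N_{n+1}$ be the cone of the counit $FUN_n\to N_n$.
After applying $U$, the counit is split by the unit. So $UN_n\to UN_{n+1}$ is zero, and $UN_{n+1}\cong UN_n\otimes_\Lambda\Theta$.
In particular, the homotopy colimit of the $N_n$ is zero.

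Put $R_n=\RHom_E(N_n,N')$. We have distinguished triangles
\[ R_{n+1}\to R_n\to\RHom_\Lambda(UN\otimes_\Lambda\Theta^n,UN')\to R_{n+1}[1]. \]
The third term has finite-dimensional cohomology, and it lies in $\cD^{\leq-n(d-1)}$ by \eqref{EqEstimate}.
So for each $i$, the tower $(H^iR_n)_n$ is eventually constant. Its limit is zero by the Milnor sequence, and hence $H^iR_n=0$ for $n\gg0$.
By descending induction on $n$, each $H^iR_n$ is finite-dimensional and $R_n\in\cD^{\leq-n(d-1)}$.
The lemma follows from the triangle for $n=0$.
\end{proof}

\begin{lem}\label{LemB}
There is an object $B\in\cD(E)$ with $UB\cong\Lambda$, unique up to isomorphism. It satisfies $\thick B=\pvd E$.
\end{lem}
\begin{proof}
We construct objects $B_n$ and morphisms $u_n\colon\Lambda\to UB_n$ with cone $J_n\cong\Theta^{n+1}[-1]$. Put $B_0=E$ and $u_0=u$.
Suppose that $u_n$ is given. By \eqref{EqEstimate}, we have $\Hom_\Lambda(J_n,\Lambda[1])=0$. So $UB_n\to J_n$ has a section $s$.
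Let $B_{n+1}$ be the cone of the adjoint morphism $FJ_n\to B_n$, and let $u_{n+1}$ be the composite $\Lambda\to UB_n\to UB_{n+1}$.
The octahedron axiom for the factorization $J_n\to UFJ_n\to UB_n$ of $s$ shows that the cone of $u_{n+1}$ is $J_n\otimes_\Lambda\Theta$, as required.
Since $UB_n\to UB_{n+1}$ kills $s$, the homotopy colimit $B$ of the $B_n$ satisfies $UB\cong\Lambda$.

If $UB'\cong\Lambda$, then an isomorphism $UB\cong UB'$ lifts to $\cD(E)$ by Lemma \ref{LemHom}, and the lift is an isomorphism.
The same lemma shows that $U\colon\add B\to\add\Lambda$ is an equivalence.

Clearly $\thick B\subseteq\pvd E$. Conversely, let $N\in\pvd E$.
Then $UN$ is a direct summand of $UN\otimes_\Lambda E$, which is perfect over $\Lambda$ because $E$ is a perfect bimodule.
After a shift, $UN$ is represented by a bounded complex of finitely generated projectives whose top term lies in degree $0$. Write this term as $UB'$ with $B'\in\add B$.
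By Lemma \ref{LemHom}, the inclusion $UB'\to UN$ lifts to a morphism $B'\to N$. The restriction of its cone is represented by a shorter complex of projectives.
By induction on the length, $N\in\thick B$.
\end{proof}

\begin{lem}\label{LemFrob}
There is a natural isomorphism $FX\cong G(X\otimes_\Lambda L)$ for $X\in\cD(\Lambda)$.
\end{lem}
\begin{proof}
The morphism $UFX\to X\otimes_\Lambda L$ given by $p$ is adjoint to a natural morphism $FX\to G(X\otimes_\Lambda L)$.
Both sides are triangle functors preserving coproducts, since $E$ is perfect over $\Lambda$. So we may assume $X=\Lambda$.
The morphism is then $E\to\RHom_\Lambda(E,L)$, $e\mapsto p(e\cdot-)$. Since $\Omega$ is injective,
\[ H^i\RHom_\Lambda(E,L)=\Hom_\Lambda(H^{d+1-i}E,\Omega). \]
On $H^0$ we obtain the isomorphism $\Lambda\to\End_\Lambda(\Omega)$, and on $H^{d+1}$ the identity of $\Omega$. The other cohomology groups vanish on both sides.
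\end{proof}

\begin{prop}\label{PropExist}
The dg algebra $\Gamma=\REnd_E(B)$ is $d$-regular, and its triple is isomorphic to $(\Lambda,\Omega,\eta)$.
The functor $\Phi=\RHom_E(B,-)$ induces an equivalence $\pvd E/\per E\simeq\cC_\Gamma$.
\end{prop}
\begin{proof}
Lemma \ref{LemHom} gives (R1), and identifies $H^0\Gamma$ with $\Lambda$. By Lemma \ref{LemB}, $\Phi$ is an equivalence $\pvd E\to\per\Gamma$.

Let $M\in\fmod\Lambda$. Then $GM\in\pvd E$, and $\Phi(GM)=\RHom_\Lambda(UB,M)=M$. So $M$ is perfect over $\Gamma$.
Write $M=X\otimes_\Lambda L$ with $X\in\pvd\Lambda$. By Lemma \ref{LemFrob},
\[ M^\vee\cong\RHom_E(GM,B)\cong\RHom_E(FX,B)\cong\RHom_\Lambda(X,\Lambda)\cong\RHom_\Lambda(M,L). \]
These isomorphisms respect the left action of $\Lambda$ on cohomology. Hence $M^\vee$ is the left module $\Hom_\Lambda(M,\Omega)$, placed in degree $d+1$.
This proves (R2) for right modules. Every finite-dimensional left module is of the form $\Hom_\Lambda(M,\Omega)$, so (R2) for left modules follows by biduality.

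The functor $\RHom_E(-,B)$ is a duality between $\thick B$ and $\per\Gamma^{\op}$. It sends $E\in\thick B$ to $B$.
So the action map $E\to\REnd_{\Gamma^{\op}}(B)^{\op}$ is a quasi-isomorphism.
As a $\Gamma$-$\Lambda$-bimodule, $B$ is isomorphic to $B_\Gamma$. Hence $E\cong E_\Gamma$ in $\cD(\Lambda^e)$ compatibly with the morphisms from $\Lambda$, and the two triples are isomorphic.

Finally, $\pvd\Gamma$ is generated by the modules $M$. By Lemma \ref{LemFrob}, it corresponds under $\Phi$ to the thick subcategory generated by $F(\pvd\Lambda)$.
This subcategory contains $E=F\Lambda$. Each $FX$ with $X\in\pvd\Lambda$ is a direct summand of $F(UFX)$, and $UFX$ is perfect over $\Lambda$. So this subcategory equals $\per E$.
\end{proof}

The next statement is a form of the double centralizer property of \cite{DG}.

\begin{prop}\label{PropRecover}
For every $d$-regular dg algebra $\Gamma$, the action map
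\[ \Gamma\to\REnd_{E_\Gamma}(B_\Gamma) \]
is a quasi-isomorphism.
\end{prop}
\begin{proof}
Write $E=E_\Gamma$, $B=B_\Gamma$ and $\Gamma'=\REnd_E(B)$.
By Proposition \ref{PropTriple} and Lemma \ref{LemHom}, we have $\Gamma'\in\cD^{\leq0}$. Since $B$ is perfect as a left $\Gamma$-module,
\[ \Gamma'\otimes_\Gamma B\cong\RHom_E(\RHom_{\Gamma^{\op}}(B,B),B)=\RHom_E(E,B)=B. \]
The composite $B=\Gamma\otimes_\Gamma B\to\Gamma'\otimes_\Gamma B\cong B$ is the identity.
So the cone $Y$ of $\Gamma\to\Gamma'$ is bounded above and satisfies $Y\otimes_\Gamma\Lambda=0$. By (F3), $Y=0$.
\end{proof}

\begin{thm}\label{ThmMain}
Let $k$ be a perfect field and $d\geq2$. The assignment
\[ A\longmapsto(H^0A,\ H^dA,\ \eta_{\tau_{\leq0}A}) \]
is a bijection from quasi-isomorphism classes of $d$-cluster tilting dg algebras to isomorphism classes of $d$-triples.
If $E$ is a model of the triple of $A$, there is a triangle equivalence
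\[ \per A\simeq\pvd E/\per E, \]
which sends $A$ to the unique object $B\in\cD(E)$ whose restriction to $H^0A$ is free of rank one.
\end{thm}
\begin{proof}
By Proposition \ref{PropTrunc}, we may work with $d$-regular dg algebras instead.
The assignment is well defined by Proposition \ref{PropTriple}. It is surjective by Propositions \ref{PropModel} and \ref{PropExist}.

Suppose that $\Gamma$ and $\Gamma'$ have isomorphic triples. After identifying these, $E_\Gamma$ and $E_{\Gamma'}$ are models of the same triple.
Proposition \ref{PropModel} gives a quasi-equivalence of their derived dg categories which commutes with restriction to $\Lambda$.
By the uniqueness in Lemma \ref{LemB}, it sends $B_\Gamma$ to $B_{\Gamma'}$.
So these two objects have quasi-isomorphic derived endomorphism algebras, and $\Gamma\simeq\Gamma'$ by Proposition \ref{PropRecover}. Thus the assignment is injective.

The last assertion follows from the injectivity and Propositions \ref{PropTrunc} and \ref{PropExist}.
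\end{proof}

We can now say which algebras occur. For $d=2$, the following describes the endomorphism algebras of all cluster tilting objects in Hom-finite, idempotent complete, algebraic triangulated categories.
Put $\cD_{\mathrm{sg}}(\Lambda^e)=\pvd\Lambda^e/\per\Lambda^e$.

\begin{cor}\label{CorWhich}
For a finite-dimensional algebra $\Lambda$, the following are equivalent.
\begin{enumerate}
\item $\Lambda\cong H^0A$ for some $d$-cluster tilting dg algebra $A$.
\item $\Lambda$ is Gorenstein of dimension at most one, and $\Omega\cong\Lambda[d+2]$ in $\cD_{\mathrm{sg}}(\Lambda^e)$ for some dualizing bimodule $\Omega$.
\end{enumerate}
\end{cor}
\begin{proof}
If $\Lambda$ is Gorenstein of dimension at most one, then $\Lambda^e$ is Gorenstein of dimension at most two. Since $d+2>2$, the map
\[ \Ext^{d+2}_{\Lambda^e}(\Omega,\Lambda)\to\cD_{\mathrm{sg}}(\Lambda^e)(\Omega,\Lambda[d+2]) \]
is bijective \cite{Bw}. A class has perfect cone exactly when its image is invertible. Now apply Theorem \ref{ThmMain}.
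\end{proof}

The two cases recalled in the introduction are recovered as follows. Part (1) is the theorem of \cite{KR2}, here over any perfect field. Part (2) is the classification of \cite{JM} for $d\geq2$.

\begin{cor}\label{CorEnds}
Let $A$ be a $d$-cluster tilting dg algebra, and put $\Lambda=H^0A$ and $\Omega=H^dA$.
In each of the following cases, $A$ is determined up to quasi-isomorphism by $\Lambda$ and $\Omega$.
\begin{enumerate}
\item $\Lambda$ has finite global dimension. In this case $\Lambda$ is hereditary, and if $\per A$ is $d$-Calabi--Yau, then it is the $d$-cluster category of $\Lambda$.
\item $\Lambda$ is self-injective.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Since $\Lambda$ is Gorenstein of dimension at most one, it is hereditary. So $\Lambda^e$ has global dimension at most two, and $\eta=0$.
In the Calabi--Yau case $\Omega\cong D\Lambda$, so the trivial extension $E=\Lambda\oplus D\Lambda[-d-1]$ is a model. For this $E$, the category $\pvd E/\per E$ is the $d$-cluster category \cite{K2}.

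(2) Two classes $\eta$ with perfect cones differ by an automorphism of $\Lambda$ in $\cD_{\mathrm{sg}}(\Lambda^e)$, which is the stable category of $\Lambda^e$-modules.
The centre of $\Lambda$ surjects onto the stable endomorphism algebra of $\Lambda$, so this automorphism lifts to a central unit.
Multiplication by this unit on $\Omega$ gives an isomorphism between the two triples.
\end{proof}

In general the heart does not determine the enhanced category, even together with $\Omega$.

\begin{ex}\label{ExFamily}
Let $k=\mathbb{C}$ and $d=2$. Take the quiver with two vertices $1,2$, two loops $x_i,y_i$ at each vertex $i$, and one arrow $a\colon1\to2$.
For $\lambda\in\mathbb{C}^\times$, consider the potential
\[ W_\lambda=w(x_1,y_1)+\lambda\,w(x_2,y_2),\qquad w(x,y)=\tfrac13(x^3+y^3)-\tfrac12(xy)^2. \]
Its completed Jacobian algebra $\Lambda$ does not depend on $\lambda$. At each vertex we have the algebra
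\[ \Lambda_0=\mathbb{C}\langle\!\langle x,y\rangle\!\rangle\big/\overline{(x^2-yxy,\ y^2-xyx)}. \]
In $\Lambda_0$ we have $x^2y=y(x^2y)x$, so $x^2y=0$. By symmetry $yx^2=y^2x=xy^2=0$. It follows that all words of length five vanish. Hence $\Lambda_0$ and $\Lambda$ are finite-dimensional.

By \cite{A} and \cite{KeY}, the completed Ginzburg algebra $\Gamma_\lambda$ of $W_\lambda$ is $2$-regular, and its cluster category $\cC_\lambda=\cC_{\Gamma_\lambda}$ is $2$-Calabi--Yau. So its triple has the form $(\Lambda,D\Lambda,\eta_\lambda)$.
We show that $\Gamma_\lambda\simeq\Gamma_\mu$ implies $\lambda=\mu$.

First, let an automorphism of $\Lambda_0$ send $x,y$ to $X,Y$. The algebra $\Lambda_0/\rad^4$ has the basis $1,x,y,xy,yx,xyx,yxy$.
Since $X^2,Y^2\in\rad^3$, we may assume, after exchanging $x$ and $y$, that $X\equiv\alpha x$ and $Y\equiv\beta y$ modulo $\rad^2$.
Comparing the coefficients of $yxy$ in $X^2=YXY$ gives $\alpha^2=\alpha\beta^2$. Likewise $\beta^2=\alpha^2\beta$. Thus $\alpha^3=\beta^3=1$.

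Next, consider the Ext algebra of the two simple $\Gamma_\lambda$-modules. Its product is dual, up to signs, to the quadratic part of the differential of $\Gamma_\lambda$ \cite[Appendix]{KeY}.
Let $\xi_i,\zeta_i\in\Ext^1$ be dual to $x_i,y_i$, and let $t_i\in\Ext^3$ be dual to the loop of degree $-2$ at $i$. Then
\[ \xi_1^3=\zeta_1^3=\pm t_1,\qquad \xi_2^3=\zeta_2^3=\pm\lambda t_2, \]
with signs independent of $\lambda$. The two products of the classes dual to $a$ and $a^*$ are $\pm t_1$ and $\pm t_2$.

A quasi-isomorphism between $\Gamma_\lambda$ and $\Gamma_\mu$ induces an isomorphism of these Ext algebras. It fixes each vertex, because of the arrow $a$.
The classes dual to $a$ and $a^*$ span the Ext groups between distinct simples in degrees $1$ and $2$. So the isomorphism multiplies $t_1$ and $t_2$ by the same scalar $c$.
By the computation of automorphisms, it sends $\xi_i$ to $\xi_i$ or $\zeta_i$, times a cube root of unity. Taking cubes gives $c=1$ and then $\lambda=\mu$.

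Thus the triples $(\Lambda,D\Lambda,\eta_\lambda)$ are pairwise non-isomorphic.
Each $\cC_\lambda$ has only countably many cluster tilting objects up to isomorphism, since rigid objects are determined by their indices \cite{DK}.
So the categories $\cC_\lambda$ give uncountably many quasi-equivalence classes of dg categories, all with the same cluster-tilted algebra $\Lambda$.
\end{ex}

\end{document}
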